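# Rigidity of Tor and the dimension inequality fail over complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two modules of finite projective dimension over a complete intersection of two quadrics with $\operatorname{Tor}_1=0$ and $\operatorname{Tor}_2\neq0$. More generally, in each codimension $c$ we determine, up to a common multiple, all finite sequences of lengths of the higher Tor modules that can occur in equal characteristic when one module has finite projective dimension. The only restriction is that there are no $c$ consecutive zeros. We also construct nonzero modules of finite length with $\operatorname{Tor}_1=0$ over isolated complete intersection singularities of every dimension. Finally, we show that the Peskine–Szpiro dimension inequality fails over complete intersections, and that the largest possible failure in codimension $c$ is exactly $c-1$.

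## 1. Introduction

Rings are commutative and Noetherian. Modules other than injective hulls are finitely generated, and $\ell$ denotes length. Modules $M,N$ over a regular local ring $R$ have the following two properties.

* **Rigidity** (Auslander [Au], Lichtenbaum [Li]). If $\operatorname{Tor}^R_i(M,N)=0$ for some $i\ge1$, then $\operatorname{Tor}^R_j(M,N)=0$ for all $j\ge i$.
* **The dimension inequality** (Serre [Se]). If $\ell(M\otimes_RN)<\infty$, then $\dim M+\dim N\le\dim R$.

Peskine and Szpiro [PS1] conjectured that both hold over any local ring when $\operatorname{pd}M<\infty$. Both conjectures are true for hypersurfaces in equicharacteristic or unramified regular rings, by Lichtenbaum [Li] and Hochster [Ho].

Extending these two theorems to complete intersections is a main motivation for studying the asymptotic behavior of Tor and Ext. This is the setting of Dao's $\eta$-invariant [Da], and of the work of Jorgensen, Şega and Thompson [JST], who extend Hochster's theorem to graded modules over graded complete intersections. We show that neither theorem extends to local complete intersections of codimension two, and we determine how badly each fails.

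### Previous results

*Rigidity.* Heitmann [He] disproved the conjecture over a ring that is not a complete intersection. Over an equicharacteristic complete intersection of codimension $c\ge 1$, the vanishing of $c+1$ consecutive Tor modules forces the vanishing of all later ones (Murthy [Mu]). If $\operatorname{pd}M<\infty$, then $c$ consecutive ones suffice (Dao [Da, Corollary 6.8]). Whether one suffices is described as a long-standing open problem in [CT]. The case where both modules have finite projective dimension is raised in [Be].

*The dimension inequality.* It holds for graded modules [PS2]. Ma [Ma] recently disproved it over a Cohen–Macaulay ring, and proved it in dimension at most two. KC [KC] gave a Gorenstein counterexample, and a Cohen–Macaulay counterexample in which both modules have finite projective dimension. These rings are obtained by gluing irreducible components. To my knowledge, the case of complete intersections was open.

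### New results

Let $k$ be any field. For $m\ge c\ge1$ put
$$R_{c,m}=\frac{k[[x_1,\dots,x_m,\;y_1,\dots,y_{m+c-1}]]}{(f_1,\dots,f_c)},\qquad f_i=\sum_{j=1}^m x_j\,y_{i+j-1}.$$
This is a complete intersection of codimension $c$ and dimension $2m-1$. It is a normal domain if $m\ge c+2$.

**Theorem A.** *Over $R=R_{2,4}$ there are modules $M,N$, both of finite projective dimension, such that*
$$\operatorname{Tor}_1^R(M,N)=0\qquad\text{and}\qquad\operatorname{Tor}_2^R(M,N)\cong k^6.$$

The construction is explicit. A second construction shows that Dao's theorem is the only constraint.

**Theorem B.** *Let $c\ge1$, and let $\lambda_1,\dots,\lambda_p$ be nonnegative integers with $\lambda_p>0$. The following are equivalent.*

1. *There are an equicharacteristic local complete intersection $R$ of codimension $c$, modules $M,N$ with $\operatorname{pd}M<\infty$, and an integer $\nu\ge1$ such that $\ell(\operatorname{Tor}_i^R(M,N))=\nu\lambda_i$ for $1\le i\le p$ and $\operatorname{Tor}^R_i(M,N)=0$ for $i>p$.*
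2. *The sequence $\lambda_1,\dots,\lambda_p$ does not contain $c$ consecutive zeros.*

*When these hold, one can take $R=R_{c,m}$ for any $m\ge p+c$, and both modules of finite projective dimension.*

Rigidity also fails over isolated singularities and in small dimension.

**Theorem C.** *Let $k$ be infinite and $d\ge0$. There are a local complete intersection $k$-algebra $R$ of dimension $d$ and codimension at most $7$, and nonzero modules $L,N$ of finite length, such that*
$$\operatorname{Tor}_1^R(L,N)=0.$$
*The ring is regular on the punctured spectrum, and is a domain if $d>0$. Moreover:*

1. *If $d\ge2$, there are a module $M$ of projective dimension two and a module $N'$ of finite length with $\operatorname{Tor}_1^R(M,N')=0\ne\operatorname{Tor}^R_2(M,N')$.*
2. *If $d=1$, there are torsion-free modules $M_1,M_2$ such that $M_1\otimes_RM_2$ is torsion-free, but $\operatorname{Tor}^R_i(M_1,M_2)\ne0$ for infinitely many $i$.*
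3. *If $d=0$, then $\operatorname{Tor}_2^R(L,N)\neq0$.*

Pham [Ph] recently found modules of finite length with $\operatorname{Tor}_1=0$ over a one-dimensional Gorenstein semigroup ring. The behavior in (2) is impossible over hypersurface domains [HW].

**Theorem D.** *Let $m\ge c\ge2$ and $R=R_{c,m}$.*

1. *There are modules $M,N$ with $\operatorname{pd}M<\infty$, $\ell(M\otimes_RN)<\infty$ and*
$$\dim M+\dim N=\dim R+c-1.$$
*No larger value is possible over any equicharacteristic complete intersection of codimension $c$.*
2. *If $m\ge2c$, there are modules $M,N$, both of finite projective dimension, with $\ell(M\otimes_RN)<\infty$ and*
$$\dim M+\dim N=\dim R+c-2,\qquad \chi^R(M,N):=\sum_i(-1)^i\ell(\operatorname{Tor}_i^R(M,N))=0.$$

Thus the dimension inequality fails over $R_{2,2}$, where both the codimension and the dimension are as small as possible in equal characteristic. It also fails over normal domains. In particular, the grading cannot be dropped from the inequality in [JST, Remark 4.5].

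For two modules of finite projective dimension over a complete intersection, Serre's vanishing statement is a theorem of Roberts [Ro] and Gillet–Soulé [GS]. Part (2) shows that positivity fails in this setting for $c=2$, and that the dimension inequality fails for $c\geq 3$.

Sections 3, 4 and 5 are independent of one another.

## 2. Preliminaries

Complexes are indexed homologically, so a module $X$ placed in degree $i$ is $X[i]$. We write $D^b(R)$ for the bounded derived category of finitely generated modules, and $(-)^\vee$ for the Matlis dual. Put
$$P=k[[x_1,\dots,x_m]],\qquad \mathfrak n=(x)P,\qquad Q=P[[y_1,\dots,y_n]],\qquad U=\operatorname{Spec}P\setminus\{\mathfrak n\}.$$

Let $\operatorname{Band}_r(z_1,\dots,z_m)$ be the $r\times(r+m-1)$ matrix whose $i$th row has $z_1,\dots,z_m$ in columns $i,\dots,i+m-1$, and zeros elsewhere. Its maximal minors generate $(z_1,\dots,z_m)^r$.

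### The rings

For $R=R_{c,m}$ we have $n=m+c-1$ and $f=\operatorname{Band}_c(x)\,y$. We always write
$$I=(y)R,\qquad A=R/I\cong P,\qquad B=R/(x)=k[[y_1,\dots,y_n]].$$
We identify $U$ with the set of nonmaximal primes of $R$ containing $I$.

**Lemma 2.1.** *The ring $R$ is a complete intersection of dimension $2m-1$. It is regular at each prime not containing $(x)$, and it is a normal domain if $m\ge c+2$. The Koszul complex $K=K(y;R)$ satisfies*
$$K\otimes_RB\simeq k,\qquad K_{\mathfrak p}\simeq\bigoplus_iA_{\mathfrak p}[i]^{\binom ci}\quad\text{for }\mathfrak p\in U.$$

*Proof.* At a prime of $Q$ containing $(f)$ but not $(x)$, the Jacobian $\partial f/\partial y=\operatorname{Band}_c(x)$ has rank $c$. So $f$ is part of a regular system of parameters there. Primes containing $(x)$ have height at least $m\ge c$. Hence $f$ is a regular sequence. The singular locus of $R$ lies in $V(x)$, which has codimension $m-c$, and normality follows from Serre's criterion.

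The first formula for $K$ is clear. At $\mathfrak p\in U$, an invertible linear change replaces $y_1,\dots,y_n$ by $f_1,\dots,f_c$ together with $n-c$ of the $y_j$. In $R_{\mathfrak p}$ the former are zero and the latter form a regular sequence. This gives the second formula. ∎

### General position

The next lemma is a form of the basic element argument of Serre and Eisenbud–Evans [EE].

**Lemma 2.2.** *Let $H\subseteq P^g$ be a submodule whose image spans a subspace of $\kappa(\mathfrak p)^g$ of dimension at least $b+m-1$, for every $\mathfrak p\in U$. Given $v_1,\dots,v_b\in P^g$, one can add elements of $H$ to the $v_i$ so that they become linearly independent in $\kappa(\mathfrak p)^g$ for every $\mathfrak p\in U$.*

*Proof.* By induction, assume that $v_1,\dots,v_{b-1}$ are independent everywhere on $U$. For a list $w=(w_0,\dots,w_s)$ in $P^g$, let $\operatorname{rk}_{\mathfrak p}w$ be the dimension of its span in $\kappa(\mathfrak p)^g/\langle v_1,\dots,v_{b-1}\rangle$. Call $w$ *good* if
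$$\operatorname{rk}_{\mathfrak p}w\ge\min(s+1,\dim P/\mathfrak p)\quad\text{for all }\mathfrak p\in U.$$
The list consisting of $v_b$ followed by generators of $H$ is good. It suffices to shorten any good list with $s\ge1$ to a good list $(w_i+a_iw_s)_{i<s}$. Repeating this ends with a good list consisting of one element of $v_b+H$.

Shortening lowers each rank by at most one. So we need only preserve the rank at primes with $\operatorname{rk}_{\mathfrak p}w=\dim P/\mathfrak p=j\le s$. By goodness, such a prime is minimal in the closed subset $\{\operatorname{rk}w\le j\}$ of $U$. Hence there are finitely many of them. Order them so that none is contained in a later one.

Suppose the $a_i$ preserve the rank at the primes preceding $\mathfrak p$, but not at $\mathfrak p$. Then at $\mathfrak p$ some member of the shortened list lies in the span of the others. Add $aw_s$ to that member, where $a$ lies in all the preceding primes and not in $\mathfrak p$. This restores the rank at $\mathfrak p$ and changes nothing at the preceding primes. ∎

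### Gorenstein rings

Let $R$ be a Gorenstein local ring. Its singularity category $D_{\rm sg}(R)$ is the quotient of $D^b(R)$ by the perfect complexes. We use three standard facts.

**(G1)** Every module $N$ fits in an exact sequence $0\to N\to N'\to X\to0$ with $\operatorname{pd}N'<\infty$ and $X$ maximal Cohen–Macaulay [AuB]. If $\operatorname{pd}M<\infty$, then $\operatorname{Tor}_{>0}(M,X)=0$. Hence $\operatorname{Tor}_i(M,N)\cong\operatorname{Tor}_i(M,N')$ for all $i\ge1$.

**(G2)** The category $D_{\rm sg}(R)$ is equivalent to the stable category of maximal Cohen–Macaulay modules [Bu]. Hence, if $X$ has finite projective dimension at all primes not containing an ideal $\mathfrak u$, then a power of $\mathfrak u$ kills $\mathrm{id}_X$ in $D_{\rm sg}(R)$.

**(G3)** Let $Z$ be a module and let $C\in D^b(R)$ have $H_i(C)=0$ for $i\le\dim R$. Then every morphism $Z\to C$ in $D_{\rm sg}(R)$ comes from $D^b(R)$. Indeed, a complete resolution of $Z$ agrees with a free resolution in degrees at least $\dim R$; see [Bu, Chapter 6].

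## 3. Explicit counterexamples

Theorems A and C both come from the following construction.

**Proposition 3.1.** *Let $m\ge2$ and $\nu=2m-2$. Let $a=(a_{ij})$ be a $c\times n$ matrix with entries in $\mathfrak n$ that has rank at least $2$ at every $\mathfrak p\in U$. Put $f_i=\sum_ja_{ij}y_j$. There is a $Q$-module $L$ of finite length with the following properties.*

1. *$(f)L=0$ and $(y)^2L=0$.*
2. *$L/\mathfrak n^2L\cong(P/\mathfrak n^2)^\nu$, with each $y_j$ acting as zero.*
3. *Let $S$ be any quotient of $Q/(f)$ over which $L$ is a module, and let $\mathfrak a\subseteq\mathfrak n$ be any ideal containing the entries of $a$. Then $\operatorname{Tor}_1^S(L,S/\mathfrak aS)=0$.*

*Proof.* Put $\nu'=3m-3$, so that $\nu'=\nu+m-1$ and $2\nu=\nu'+m-1$.

We first choose maps $Z_1,\dots,Z_n\colon P^\nu\to P^{\nu'}$ such that
$$\rho=(\rho_1,\dots,\rho_c)\colon(P^\nu)^c\to P^{\nu'},\qquad\rho_i=\sum_ja_{ij}Z_j,$$
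has cokernel of finite length. As the $Z_j$ vary, each row of $\rho$ ranges independently over a submodule $H\subseteq P^{c\nu}$. This submodule is a direct sum of $\nu$ copies of the column space of $a$. It spans a space of dimension at least $2\nu=\nu'+m-1$ at each point of $U$. By Lemma 2.2, the $\nu'$ rows can be chosen independent everywhere on $U$, as required.

Next choose $s\ge2$ such that $x_1^s,\dots,x_m^s$ annihilate $\operatorname{coker}\rho$. Define
$$\sigma=\operatorname{Band}_\nu(x_1^s,\dots,x_m^s)\colon P^{\nu'}\to P^\nu,\qquad L=\operatorname{coker}(\sigma\rho),\qquad Y_j=\sigma Z_j.$$
Both $\sigma$ and $\rho$ are surjective on $U$, so $L$ has finite length.

The entries of $Z_j\sigma$ annihilate $\operatorname{coker}\rho$, so $\operatorname{im}(Z_j\sigma)\subseteq\operatorname{im}\rho$. Therefore
$$Y_j(P^\nu)\subseteq\operatorname{im}\sigma,\qquad Y_j(\operatorname{im}\sigma)\subseteq\operatorname{im}(\sigma\rho).$$
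It follows that the $Y_j$ induce endomorphisms of $L$, and that any product of two of them is zero on $L$. Letting $y_j$ act as $Y_j$ makes $L$ a $Q$-module killed by $(y)^2$. The element $f_i$ acts as $\sum_ja_{ij}Y_j=\sigma\rho_i$, which is zero on $L$. This proves (1). Part (2) holds because $\sigma$ has entries in $\mathfrak n^2$.

For (3), let $E=(S/\mathfrak aS)^\vee$, an injective $S/\mathfrak aS$-module. By Matlis duality, we must show that every extension of $S$-modules
$$0\to E\to X\to L\to0$$
splits. Lift $P^\nu\to L$ to a $P$-linear map $e\colon P^\nu\to X$. For $v\in P^\nu$, the element $y_je(v)-e(Y_jv)$ lies in $E$, so it is killed by $\mathfrak a$. Hence
$$0=f_i\,e(v)=\sum_ja_{ij}\,y_je(v)=\sum_ja_{ij}\,e(Y_jv)=e(\sigma\rho_iv).$$
Thus $e$ factors through $L$, and $X=E\oplus L$ as a $P$-module. In particular $E\cap\mathfrak aX=0$. So $E\to X/\mathfrak aX$ is an injection of $S/\mathfrak aS$-modules, and it splits. This gives an $S$-linear retraction $X\to E$. ∎

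### Proof of Theorem A

Let $R=R_{2,4}$, so $\dim R=7$ and $\dim B=5$. Apply Proposition 3.1 with $a=\operatorname{Band}_2(x)$ and $\mathfrak a=\mathfrak n$. It gives an $R$-module $L$ of finite length with
$$L\otimes_RB\cong k^6,\qquad\operatorname{Tor}^R_1(L,B)=0.$$

Let $F$ be the minimal free resolution of $L$, and write $(-)^*=\operatorname{Hom}_R(-,R)$. Since $\operatorname{Ext}^j_R(L,R)=0$ for $j<7$, the complex
$$0\to F_0^*\to F_1^*\to\dots\to F_7^*$$
is a free resolution of a module $M$. For $i\ge1$ we get
$$\operatorname{Tor}_i^R(M,B)=H^{7-i}\operatorname{Hom}_B(F\otimes_RB,B)\cong\operatorname{Ext}^5_B\bigl(\operatorname{Tor}^R_{2-i}(L,B),B\bigr).$$
The isomorphism holds because $F\otimes_RB$ has homology of finite length and $B$ is regular of dimension $5$. So $\operatorname{Tor}_1^R(M,B)=0$ and $\operatorname{Tor}^R_2(M,B)\cong k^6$. By (G1), we can replace $B$ by a module $N$ of finite projective dimension. ∎

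**Remark.** Here no general position argument is needed. The $2\times2$ minors of $a$ generate $\mathfrak n^2$, so every $\rho$ with entries in $\mathfrak n^2$ arises from some $Z_j$. One can take
$$\rho=\operatorname{Band}_9(x_1^2,\dots,x_4^2),\qquad\sigma=\operatorname{Band}_6(x_1^{18},\dots,x_4^{18}),$$
with the $Z_j$ linear. Then $L$, $M$ and $B$ are completions of graded modules, where $\deg x_i=1$ and $\deg y_j=19$. So rigidity fails in the graded setting as well.

### Proof of Theorem C

Let $m\ge3$ be minimal with $2m+1\ge d+5$. Put $n=m+1$ and $c=2m+1-d$. Then $5\le c\le7$, and $c\ge6$ if $d\le1$.

*Step 1: the modules.* Let $a=\operatorname{Band}_2(x_1^2,\dots,x_m^2)$, and let $f_1,f_2$ be the entries of $ay$.

Consider the space of $3\times m$ matrices over $k$ whose antidiagonal sums all vanish. It has dimension $2m-2\ge n$. It contains no matrix of rank one, even after extending $k$, because the antidiagonal sums of a rank one matrix are the coefficients of a product of two nonzero polynomials. Choose independent matrices $b_1,\dots,b_n$ in this space. Then $b=\sum_jy_j^2b_j$ has rank at least $2$ at every nonmaximal prime of $k[[y]]$. Let $g_1,g_2,g_3$ be the entries of $bx$.

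Proposition 3.1 applied to $a$ gives a module $L$. Applied to $b$, with the roles of $x$ and $y$ exchanged, it gives a module $N$. The $g_i$ lie in $(y)^2$ and so kill $L$. The $f_i$ lie in $(x)^2$ and so kill $N$. Thus $L$ and $N$ are modules over $S=Q/(f,g)$, and $N$ is a module over $\bar S=S/(x)^2$.

For every $S$-module $X$ there is a change of rings exact sequence
$$\operatorname{Tor}_1^S(X,\bar S)\otimes_{\bar S}N\to\operatorname{Tor}_1^S(X,N)\to\operatorname{Tor}_1^{\bar S}(X\otimes_S\bar S,N)\to0.$$
For $X=L$, parts (2) and (3) of Proposition 3.1 give
$$\operatorname{Tor}_1^S(L,N)\cong\operatorname{Tor}_1^{\bar S}(\bar S/(y),N)^{\nu}.$$
For $X=S/(y)$, the sequence shows that $\operatorname{Tor}_1^{\bar S}(\bar S/(y),N)$ is a quotient of $\operatorname{Tor}_1^S(S/(y),N)$. The latter is zero by part (3) applied to $N$. So $\operatorname{Tor}_1^S(L,N)=0$, or equivalently $\operatorname{Ext}^1_S(L,N^\vee)=0$.

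*Step 2: the ring.* Choose $e\ge2$ with $(x,y)^e\subseteq(\operatorname{ann}L)(\operatorname{ann}N)$. Let $V\subseteq k[x,y]$ be spanned by the monomials of degrees $e$ and $e+1$. Obtain $h_1,\dots,h_c$ by adding general elements of $V$ to the members of the list $f_1,f_2,g_1,g_2,g_3,0,\dots,0$. Put
$$R=k[x,y]_{(x,y)}/(h_1,\dots,h_c).$$

Any linear system containing $V$ defines an immersion of $\mathbb A^{2m+1}\setminus\{0\}$ into projective space. By successive applications of Bertini's theorems, $V(h)\setminus\{0\}$ is smooth of dimension $d$, and it is irreducible if $d>0$. So $R$ is a complete intersection with the stated properties.

Any extension of $L$ by $N^\vee$ over $R$ is killed by $(x,y)^e$, hence by the $f_i$ and $g_i$. It is therefore an extension of $S$-modules, and it splits. Thus
$$\operatorname{Ext}^1_R(L,N^\vee)=0\qquad\text{and}\qquad\operatorname{Tor}_1^R(L,N)=0.$$

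If $d\le1$, the same argument applies to $R'=k[x,y]_{(x,y)}/(h_1,\dots,h_{c-1})$. The change of rings sequence
$$\operatorname{Tor}_2^R(L,N)\to L\otimes_RN\to\operatorname{Tor}_1^{R'}(L,N)=0$$
then shows that $\operatorname{Tor}_2^R(L,N)\ne0$. This proves (3).

*Step 3: parts (1) and (2).* Let $F$ be the minimal free resolution of $L$ over $R$, and put $M=\operatorname{coker}(F_1^*\to F_2^*)$.

If $d\ge2$, then $0\to F_0^*\to F_1^*\to F_2^*$ resolves $M$. Hence
$$\operatorname{Tor}_1^R(M,N^\vee)=\operatorname{Ext}^1_R(L,N^\vee)=0,\qquad \operatorname{Tor}_2^R(M,N^\vee)=\operatorname{Hom}_R(L,N^\vee)\ne0.$$
This proves (1).

If $d=1$, let $M_1=M$ and let $M_2$ be a first syzygy of $N^\vee$. We have $\operatorname{Ext}_R^j(L,R)=0$ for $j\ge2$. So $M_1$ embeds in $F_3^*$, and
$$\operatorname{Ext}_R^2(L,M_2)=0,\qquad\operatorname{Ext}_R^3(L,M_2)\cong\operatorname{Tor}^R_2(L,N)^\vee\ne0.$$
The first equality says that $M_1\otimes M_2$ embeds in $F_3^*\otimes M_2$, so it is torsion-free. The second exhibits a nonzero Tate Tor module of the pair $(M_1,M_2)$. Over a complete intersection, the vanishing of $\operatorname{Tor}_i$ for $i\gg0$ forces all Tate Tor modules to vanish [AvB, Theorem 4.9]. This proves (2). ∎

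## 4. All patterns of Tor

Fix $R=R_{c,m}$. A direct sum of shifts of $K=K(y;R)$ can have any prescribed lengths of homology after tensoring with $B$, but it is far from being a resolution. We will modify such a complex so as to remove much of its homology on $U$, without changing its tensor product with $B$.

Let $\mathcal D\subseteq D^b(R)$ consist of the complexes whose homology is supported on $V(I)$. Morphism modules in $\mathcal D$ are finitely generated and commute with localization. We use the following terms.

* *Locally* means after localizing at each $\mathfrak p\in U$. We write $E\approx E'$ if $E$ and $E'$ are locally isomorphic. No compatibility between the local isomorphisms is required.
* Two perfect complexes $E,E'\in\mathcal D$ are *equivalent* if $E\otimes^{\mathbf L}_RB\simeq E'\otimes^{\mathbf L}_RB$ in $D^b(B)$.
* A *cell* is an object $D_r[i]$, where $D_r=R/I^r$ and $r\ge1$. Note that $D_1=A$.
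* A complex $C$ *contains $s$ copies* of a cell $X$ if $X^s$ is locally a direct summand of $C$.

A localized cell $X_{\mathfrak p}$ has a local endomorphism ring, so it cancels from direct sums. Indeed, after composing an isomorphism $X_{\mathfrak p}\oplus T\to X_{\mathfrak p}\oplus T'$ with an elementary automorphism, its component $X_{\mathfrak p}\to X_{\mathfrak p}$ is a unit. Gaussian elimination then gives $T\cong T'$. We use this cancellation without further comment.

**Lemma 4.1.** *Suppose that $C\in\mathcal D$ contains $b+m-1$ copies of a cell $X$.*

1. *For any $\pi\colon C\to X^b$ and any $s\geq 1$, there is $\rho\in(x)^s\operatorname{Hom}(C,X^b)$ such that $\pi+\rho$ is locally a split epimorphism.*
2. *There is a morphism $X^b\to C$ that is locally a split monomorphism.*

*Proof.* Write $X=D_r[i]$, and let $\iota_1,\dots,\iota_g$ generate $\operatorname{Hom}(X,C)$. For $\phi\colon C\to X$, let $v(\phi)\in A^g=P^g$ be the reduction modulo $I$ of $(\phi\iota_1,\dots,\phi\iota_g)\in D_r^g$.

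A morphism $(\phi_1,\dots,\phi_t)\colon C\to X^t$ is a split epimorphism at $\mathfrak p$ exactly when the vectors $v(\phi_j)$ are independent in $\kappa(\mathfrak p)^g$. So the hypothesis implies that $H=v\bigl((x)^s\operatorname{Hom}(C,X)\bigr)$ spans a space of dimension at least $b+m-1$ at each $\mathfrak p\in U$. Lemma 2.2 gives (1). The proof of (2) is the same with the arrows reversed. ∎

The next lemma is the main tool. It lets us attach cells to a perfect complex while staying in its equivalence class. The price is an equal number of cells that were already present as local summands.

**Lemma 4.2 (surgery).** *Let $E\in\mathcal D$ be perfect, let $X$ be a cell, and let $C$ be the cone of a morphism $X^b[-1]\to E$. If $C$ contains $b+m-1$ copies of $X$, then $E$ is equivalent to a perfect complex $E'\in\mathcal D$ with $C\approx E'\oplus X^b$.*

*Proof.* The complex $E$ is the fiber of the natural map $\pi\colon C\to X^b$. By Lemma 2.1, $X$ is perfect at every nonmaximal prime. By (G2), some $(x)^s$ with $s\ge1$ kills $\mathrm{id}_X$ in $D_{\rm sg}(R)$.

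Choose $\rho$ as in Lemma 4.1(1), and let $E'$ be the fiber of $\pi+\rho$. Then $C\approx E'\oplus X^b$. In $D_{\rm sg}(R)$ we have $\pi+\rho=\pi$, which is an isomorphism, so $E'$ is perfect. Since $(x)B=0$, we have $\rho\otimes^{\mathbf L}B=0$. Hence $E'\otimes^{\mathbf L}B\simeq E\otimes^{\mathbf L}B$. ∎

**Lemma 4.3 (thickening).** *For each $l\ge1$ there are integers $g_l\ge e_l\ge0$ with the following property. If $E\in\mathcal D$ is perfect and*
$$E\approx T\oplus D_l[i]^m\oplus A[i]^{g_l+m},$$
*then $E$ is equivalent to a perfect complex*
$$E'\approx T\oplus D_{l+1}[i]\oplus D_l[i]^{m-1}\oplus A[i]^{g_l+m-e_l}.$$

*Proof.* The $A$-module $I^l/I^{l+1}$ is locally free on $U$, because $R$ and $A$ are regular there. Let $e_l$ be its rank. Generators of its $A$-dual give a locally split monomorphism $I^l/I^{l+1}\to A^{g_l}$. Compose it with the connecting morphism of $0\to I^l/I^{l+1}\to D_{l+1}\to D_l\to0$. This gives
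$$\epsilon\colon D_l[-1]\to A^{g_l},\qquad\operatorname{cone}(\epsilon)\approx D_{l+1}\oplus A^{g_l-e_l}.$$

By Lemma 4.1(2), there is a locally split monomorphism $\iota\colon A[i]^{g_l}\to E$. The cone of $\iota\circ\epsilon[i]$ is locally
$$T\oplus D_l[i]^m\oplus D_{l+1}[i]\oplus A[i]^{g_l+m-e_l}.$$
Apply Lemma 4.2 with $X=D_l[i]$ and $b=1$. ∎

**Proposition 4.4.** *Let $E\in\mathcal D$ be perfect, with $E\approx\bigoplus_{i\ge0}A[i]^{h_i}$. Suppose that*
$$\gamma_j:=h_j-h_{j-1}+\dots+(-1)^jh_0>0\qquad\text{for }0\le j\le q.$$
*Then for all $\nu\gg0$, the complex $E^\nu$ is equivalent to a perfect complex $G\in\mathcal D$ such that $H_i(G)$ has finite length for all $i<q$.*

*Proof.* We prove the following statement by induction on $j\le q$. The case $j=q$ is the proposition.

> $(*_j)$ There is $W\in\mathcal D$, independent of $\nu$, with $H_i(W)$ of finite length for $i<j$, such that for $\nu\gg0$ the complex $E^\nu$ is equivalent to a perfect complex
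> $$G\approx W\oplus A[j]^{s_j}\oplus\bigoplus_{i>j,\;h_i>0}A[i]^{s_i}.$$
> Here $s_j-\gamma_j\nu$ and the numbers $s_i-h_i\nu$ for $i>j$ are independent of $\nu$.

For $j=0$ take $G=E^\nu$ and $W=0$. Assume $(*_j)$ with $j<q$.

*Step 1: remove all but $m$ copies of $A[j]$.* Choose a locally split monomorphism $A[j]^{s_j-m}\to G$. Since $h_{j+1}-\gamma_j=\gamma_{j+1}>0$, Lemma 4.2 applies to it with $X=A[j+1]$ when $\nu$ is large. So we may assume that
$$G\approx W'\oplus\bigoplus_{i>j,\;h_i>0}A[i]^{s_i},\qquad W'=W\oplus A[j]^m,$$
where now $s_{j+1}-\gamma_{j+1}\nu$ is independent of $\nu$.

*Step 2: choices independent of $\nu$.* The homology of $W'$ is $I$-power torsion, so
$$\varinjlim_r\operatorname{Hom}(D_r[j],W')=H_j(\mathbf R\Gamma_IW')=H_j(W').$$
Fix $r\ge2$ such that the morphisms from $X=D_r[j]$ to $W'$ are jointly surjective on $H_j$.

Let $\mathcal S$ be the finite list of cells consisting of $D_l[j+1]$ for $1\le l\le r$, and $A[i]$ for $i>j+1$ with $h_i>0$. Put
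$$W_0=W'\oplus\bigoplus_{Y\in\mathcal S}Y^m.$$
Suppose $\operatorname{Hom}(X,W_0)$ is generated by $\mu$ elements, and put $b=m\mu$. Fix $\sigma_0\colon X^b\to W_0$ whose components generate $\operatorname{Hom}(X,W_0)$, and let $W_1$ be its cone. The map $\sigma_0$ is surjective on $H_j$. Hence $H_i(W_1)$ has finite length for all $i\le j$.

*Step 3: make thick cells.* Apply Lemma 4.3 repeatedly in degree $j+1$. First make $(r-1)(b+2m)$ copies of $D_2[j+1]$. Then convert all but $b+2m$ of them into copies of $D_3[j+1]$, and continue in this way. The number of copies of $A[j+1]$ consumed is independent of $\nu$, so this is possible for large $\nu$. We may therefore assume that
$$G\approx W'\oplus\bigoplus_{Y\in\mathcal S}Y^{s_Y},$$
where every $s_Y\ge b+2m$, with equality for $Y=D_l[j+1]$ and $2\le l\le r$.

*Step 4: remove the remaining homology in degree $j$.* For $Y\in\mathcal S$, Lemma 4.1(1) gives a locally split epimorphism $G\to Y^{s_Y-m}$. Pass to its fiber, and repeat for the other members of $\mathcal S$. We obtain a locally split monomorphism $G_0\to G$ with $G_0\approx W_0$ and with local complement $\bigoplus_YY^{s_Y-m}$.

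The $D_r$-module $H=\operatorname{Hom}(X,G_0)$ is locally generated by $\mu$ elements. We claim that $b=m\mu$ elements of $H$ generate it at all points of $U$ simultaneously. By prime avoidance and Nakayama's lemma, $\mu$ elements can be chosen to generate $H$ at any finite set of incomparable primes in $U$. Apply this to the minimal primes in the support of the quotient of $H$ by the elements already chosen. Each round lowers the dimension of that quotient, so it has finite length after at most $m$ rounds. This proves the claim.

These $b$ elements define $\sigma\colon X^b\to G_0$. Over the local ring $(D_r)_{\mathfrak p}$, two surjections from $(D_r)_{\mathfrak p}^b$ onto the same module differ by an automorphism of $(D_r)_{\mathfrak p}^b$. Thus $\sigma$ and $\sigma_0$ are locally isomorphic morphisms, and $\operatorname{cone}(\sigma)\approx W_1$. The cone of the composite $X^b\to G_0\to G$ is therefore locally
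$$W_1\oplus\bigoplus_{Y\in\mathcal S}Y^{s_Y-m}.$$

This cone contains $b+m$ copies of $X[1]=D_r[j+1]$. By Lemma 4.2, $G$ is equivalent to a perfect complex that is locally the displayed sum with $b$ of these copies removed. Take the new $W$ to be the sum of $W_1$ and the remaining cells $D_l[j+1]$ with $l\ge2$. It is independent of $\nu$, and $(*_{j+1})$ follows. ∎

### Proof of Theorem B

**(2) ⇒ (1).** Let $R=R_{c,m}$ with $m\ge p+c$, and recall that $n=m+c-1$. Put $\lambda_0=\lambda_{-1}=1$ and
$$E=\bigoplus_{i=-1}^pK[p-i]^{\lambda_i},\qquad\beta(t)=\sum_{i=-1}^p\lambda_it^{p-i}.$$
By Lemma 2.1, $E\approx\bigoplus_j A[j]^{h_j}$ with $\sum h_jt^j=(1+t)^c\beta(t)$. Hence
$$\sum_j\gamma_jt^j=(1+t)^{c-1}\beta(t).$$
The polynomial $\beta$ has nonzero constant term and degree $p+1$, and it has no $c$ consecutive zero coefficients in between. So $\gamma_j>0$ for $0\le j\le p+c$.

Proposition 4.4 gives $\nu\ge1$ and a perfect complex $G\in\mathcal D$ such that
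$$G\otimes^{\mathbf L}_RB\simeq\bigoplus_ik[p-i]^{\nu\lambda_i},\qquad\ell(H_i(G))<\infty\ \text{ for }i<p+c.$$
By Nakayama's lemma, $H_i(G)=0$ for $i<0$. For $0\le i<p+c$, the module $H_i(G)$ has grade at least $\dim R=n+m-c\ge n+p$. For $i\ge p+c$, it has grade at least $\operatorname{ht}I=n-c$. The spectral sequence $\operatorname{Ext}^s_R(H_i(G),R)\Rightarrow\operatorname{Ext}_R^{s+i}(G,R)$ now shows that
$$\operatorname{Ext}^j_R(G,R)=0\quad\text{for }j<n+p.$$

Let $F$ be a bounded complex of finite free modules representing $\mathbf R\operatorname{Hom}_R(G,R)[n+p]$. Then $H_i(F)=0$ for $i\ge1$. Since $\mathbf R\operatorname{Hom}_B(k,B)\simeq k[-n]$, we also have
$$F\otimes_RB\simeq\mathbf R\operatorname{Hom}_B(G\otimes^{\mathbf L}_RB,B)[n+p]\simeq\bigoplus_ik[i]^{\nu\lambda_i}.$$
The module $M=\operatorname{coker}(F_1\to F_0)$ has the finite free resolution $F_{\ge0}$. Therefore $\operatorname{Tor}_i^R(M,B)$ is $k^{\nu\lambda_i}$ for $1\le i\le p$, and zero for $i>p$. By (G1), we can replace $B$ by a module of finite projective dimension.

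**(1) ⇒ (2).** This is due to Dao [Da, Corollary 6.8]; we include a short proof. After completing, write $R$ as the quotient of an equicharacteristic regular local ring $Q'$ by a regular sequence of length $c$. There is a spectral sequence
$$E^2_{s,t}=\operatorname{Tor}_s^R(M,N)^{\binom ct}\Longrightarrow\operatorname{Tor}^{Q'}_{s+t}(M,N).\tag{4.1}$$

Suppose that $\lambda_j=\dots=\lambda_{j+c-1}=0$, where $1\le j\le p-c$. The nonzero terms of total degree at least $j+c$ are then exactly those with $s\ge j+c$. Their alternating sum of lengths is zero. The only differentials leaving this region start in total degree $j+c$. Hence
$$\sum_{i\ge j+c}(-1)^{i-j-c}\,\ell\bigl(\operatorname{Tor}_i^{Q'}(M,N)\bigr)\le0.$$
Over $Q'$, a partial Euler characteristic starting in degree at least $2$ is positive unless all its terms vanish [Li]. But $\operatorname{Tor}^{Q'}_{p+c}(M,N)\cong\operatorname{Tor}_p^R(M,N)\ne0$, a contradiction. ∎

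## 5. The dimension inequality

The next proposition combines two known ideas. One is the observation of Thomason and Trobaugh [TT] that $X\oplus X[1]$ extends to a perfect complex from an open set on which $X$ is perfect. The other is the method of Roberts and Srinivas [RS] for turning a perfect complex into a module.

**Proposition 5.1.** *Let $R$ be a Gorenstein local ring and let $u=u_1,\dots,u_h$ be a regular sequence, with $h\ge1$. Let $X$ be a module that has finite projective dimension at each prime not containing $(u)$. For $s\gg0$ and every $X$-regular element $t\in(u)^s$, there is an exact sequence*
$$0\to T\to M\to X/tX\to0$$
*with $\operatorname{pd}M<\infty$ and $\operatorname{Supp}T\subseteq V(u)$.*

*Proof.* Call an object of $D^b(R)$ *torsion* if its homology is supported on $V(u)$. The modules $K_r=R/(u_1^r,\dots,u_h^r)$ are torsion and have finite projective dimension.

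*Step 1.* If $C$ is torsion, then $\varinjlim_r\operatorname{Hom}(K_r[i],C)=H_i(C)$. So we can kill the lowest homology of $C$ by taking the cone of a morphism from a sum of copies of some $K_r[i]$. Repeating this, $C$ becomes isomorphic in $D_{\rm sg}(R)$ to a torsion complex $C'$ with $H_i(C')=0$ for $i\le\dim R$. By (G3), every morphism in $D_{\rm sg}(R)$ from a module to $C$ is then represented by a morphism to $C'$ in $D^b(R)$.

*Step 2.* Let $G$ be a maximal Cohen–Macaulay module isomorphic to $X$ in $D_{\rm sg}(R)$. By (G2), we may choose $s$ so that $(u)^s$ kills $\mathrm{id}_X$ there. The torsion module $Z=G/(u_1^s,\dots,u_h^s)G$ is an iterated cone of zero morphisms in $D_{\rm sg}(R)$. So $Z\cong X\oplus X'$ in $D_{\rm sg}(R)$, for some $X'$.

The endomorphism $0\oplus\mathrm{id}_{X'}$ of $Z$ has cone $X\oplus X[1]$. By Step 1, this cone is isomorphic in $D_{\rm sg}(R)$ to a torsion complex. We also have $X/tX\cong X\oplus X[1]$ in $D_{\rm sg}(R)$, since $t$ acts as zero there.

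By Step 1 again, there is a morphism $X/tX\to C'$ in $D^b(R)$ that becomes an isomorphism in $D_{\rm sg}(R)$, where $C'$ is torsion and $H_i(C')=0$ for $i\le\dim R$. Its fiber $F$ is perfect. It has no homology in negative degrees, it has $H_0(F)=X/tX$, and $H_i(F)$ is torsion for $i>0$.

*Step 3.* Suppose that the highest nonzero homology of $F$ is $H=H_j(F)$, with $j>0$. For each $\mathfrak p\in\operatorname{Ass}H$, extend $u$ to a regular sequence $v$ in $\mathfrak p$ of length $\operatorname{ht}\mathfrak p$. Since $R$ is Gorenstein, the injective hull of $R/\mathfrak p$ is
$$\varinjlim_r\,\bigl(R/(v_1^r,v_2^r,\dots)\bigr)_{\mathfrak p}.$$

The inclusion of $H$ in its injective hull $E(H)$ is induced by a morphism $F\to E(H)[j]$. As $F$ is perfect, this factors through $T'[j]$, where $T'$ is a finite direct sum of modules $R/(v_1^r,v_2^r,\dots)$. The module $T'$ is torsion and has finite projective dimension, and $H\to T'$ is injective.

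Replace $F$ by the fiber of $F\to T'[j]$. This keeps $F$ perfect and kills $H_j$. The only other change in homology is that $H_{j-1}$ is replaced by an extension of $H_{j-1}$ by $T'/H$. After finitely many steps, $F$ is a module $M$ of the required form. ∎

### Proof of Theorem D

**(1)** By Lemma 2.1, $A$ has finite projective dimension at every nonmaximal prime of $R$. Apply Proposition 5.1 with $X=A$, with $u$ a system of parameters, and with $t$ a high power of $x_1$. We obtain
$$0\to T\to M\to A/tA\to0,\qquad\ell(T)<\infty,\quad\operatorname{pd}M<\infty.\tag{5.1}$$
The support of $M$ is $V(x_1,y_1,\dots,y_n)$. So $M\otimes_RB$ has finite length, and
$$\dim M+\dim B=(m-1)+(m+c-1)=\dim R+c-1.$$

The upper bound follows from Hochster's argument [Ho]. Let $R$ be any equicharacteristic complete intersection of codimension $c$, and suppose $\operatorname{pd}M<\infty$ and $\ell(M\otimes_R N)<\infty$. The spectral sequence (4.1) gives $\chi^{Q'}(M,N)=0$. Serre's dimension inequality and positivity theorem over $Q'$ [Se] then give
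$$\dim M+\dim N<\dim Q'=\dim R+c.$$

**(2)** Let $R=R_{c,m}$ with $m\ge2c$, and keep the module $M$ of (5.1). Write $f=\Theta x$, where $\Theta=(y_{i+j-1})$ is a $c\times m$ matrix. Let $\Sigma\subseteq V(x)$ be the locus where $\Theta$ has rank less than $c$. The ring $R$ is regular along $V(x)\setminus\Sigma$. So $B$ has finite projective dimension outside $\Sigma$.

For each $\xi\in\mathbb P^{c-1}$, the equation $\xi\Theta=0$ imposes $m$ independent linear conditions on $y$. Hence $\dim\Sigma\le(c-1)+(n-m)=2c-2$, and $\Sigma$ has codimension at least $m$ in $\operatorname{Spec}R$. Also $\Sigma$ meets $V(I)$ only at the closed point. By prime avoidance, the ideal of $\Sigma$ contains an $R$-regular sequence $u_1,\dots,u_m$ that is a system of parameters on $A$.

We have $\dim V(u)=m-1<n-1$. In particular $(u)B\ne0$. As $B$ is a domain, Proposition 5.1 applies to $X=B$. It gives a module $N$ of finite projective dimension that is an extension of a module $B/t'B$, with $t'$ nonzero in $B$, by a module supported on $V(u)$.

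Thus $\dim N=n-1$. The support of $N$ lies in $V(x)\cup V(u)$, which meets $V(I)$ only at the closed point. Therefore $\ell(M\otimes_RN)<\infty$, and
$$\dim M+\dim N=(m-1)+(m+c-2)=\dim R+c-2.$$

Finally, $\chi^R(-,N)$ is defined and additive on modules supported on $V(I)$. So it vanishes on the cokernel of any injective endomorphism of such a module. This applies to $A/tA$, and also to $k=k[[x_1]]/(x_1)$, so $\chi^R(-,N)$ vanishes on all modules of finite length. Now (5.1) gives $\chi^R(M,N)=0$. ∎
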